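# How long it takes to build a clique

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beck asked how many moves Maker needs to build $K_k$ in the Maker–Breaker game on the infinite complete graph. We show that the answer is $2^{(2/3+o(1))k}$, raising the lower bound from $2^{k/2}$ to match the exponent of Gebauer's strategy. The same argument answers a question of Feige, Gamarnik, Neeman, Rácz and Tetali: for $1\le\delta<2$, the largest clique that can be found in $G(n,1/2)$ with $n^\delta$ adaptive edge queries has $(1+\delta/2+o(1))\log_2 n$ vertices. The proofs build on the weight method that Conlon, Fox, Grinshpun and He developed for online Ramsey numbers.

## 1. Introduction

### Beck's problem

Maker and Breaker alternately claim one unclaimed edge of the infinite complete graph, with Maker starting. Let $\tau(k)$ be the least number of moves in which Maker can force a copy of $K_k$ in her graph. Beck [3, Open Problem 25.1] asked how large $\tau(k)$ is. The best previous bounds we know of are
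$$2^{k/2}\le \tau(k)\le k^{O(1)}\,2^{2k/3}.$$
The lower bound is due to Beck [3] and the upper bound to Gebauer [9]. We determine the exponent.

**Theorem 1.** For all sufficiently large $k$,
$$\tau(k)>2^{2k/3-7k^{11/12}}.$$
Consequently $\lim_{k\to\infty}\tau(k)^{1/k}=2^{2/3}$.

### The clique query problem

An algorithm with unlimited computing power asks whether chosen pairs of vertices are edges of $G(n,1/2)$. For $1\le\delta<2$, let $\alpha_\star(\delta,\ell)$ be the supremum of those $\alpha$ for which, when $n$ is large, $n^\delta$ queries made in $\ell$ rounds suffice to output a clique of size $\alpha\log_2 n$ with probability at least $1/2$. Full adaptivity is denoted by $\ell=\infty$.

Feige, Gamarnik, Neeman, Rácz and Tetali [8] observed that one can attain $\alpha=1+\delta/2$: run the greedy algorithm until $n^{\delta/2}$ candidates remain, then query all pairs of candidates. They asked whether any algorithm does better. They also proved [8, Section 2] that
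$$\alpha_\star(\delta,1)=\delta,\qquad \alpha_\star(\delta,2)\ge\min\{4\delta/3,\,1+\delta/2\},\qquad \alpha_\star(\delta,3)\ge 1+\delta/2. \tag{1}$$

The best previous upper bound for adaptive algorithms is
$$\alpha_\star(\delta,\infty)\le 1+\sqrt{1-(2-\delta)^2/2},$$
due to Alweiss, Ben Hamida, He and Moreira [1]; see [11] for a recent account. Feige and Ferster [7] proved that $\alpha_\star(\delta,2)=4\delta/3$ for $\delta\le 6/5$. Csóka and Pongrácz [5] improved the upper bounds for finite $\ell\ge3$, obtaining for example $\alpha_\star(1,3)\le 1+1/\sqrt3$.

Say that an algorithm *reveals* a $K_k$ if it queries all pairs of some $k$-set and all of them are edges.

**Theorem 2.** For every $p_0\in(0,1)$ there is $k_0$ such that the following holds. Let $k\ge k_0$ and $0<p\le p_0$, and let $n,N$ be positive integers with
$$n\sqrt N\le p^{-(k-10k^{11/12})}. \tag{2}$$
Then every adaptive algorithm making at most $N$ queries to $G(n,p)$ reveals a $K_k$ with probability at most $p^{k^{7/4}}$.

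**Corollary 3.** We have $\alpha_\star(\delta,\ell)=1+\delta/2$ for all $1\le\delta<2$ and $3\le\ell\le\infty$. The same holds for $\ell=2$ and $6/5\le\delta<2$.

Together with [7, 8], this determines $\alpha_\star(\delta,\ell)$ for every $\delta\in[1,2)$ and every $\ell$.

As a by-product we improve the bounds of Conlon, Fox, Grinshpun and He [4]. The online Ramsey number $\tilde r(k,k)$ is the number of edges Builder must draw to force a monochromatic $K_k$ when Painter immediately colours each edge red or blue. Let $f(K_k,p)$ be the number of queries needed to reveal a $K_k$ with probability at least $1/2$ in the infinite random graph of density $p$.

**Corollary 4.** For every $p_0\in(0,1)$, all sufficiently large $k$, and all $0<p\le p_0$,
$$\tilde r(k,k)>2^{2k/3-7k^{11/12}},\qquad f(K_k,p)>p^{-2k/3+7k^{11/12}}.$$

The previous constant in these exponents was $2-\sqrt2\approx0.586$ (see [4] and [13]). The constant $2/3$ is the one conjectured in [4] for $f(K_k,p)$ and for a random Painter.

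### The method

The key idea of [4] is to weight each vertex set by the conditional probability that it becomes a clique, and to charge for the set only from the moment it becomes *critical*. In [4], a set becomes critical when its vertex cover number reaches a threshold. We use a much later moment, when only $D=o(k^2)$ of its pairs remain undecided.

To bound the weight of the critical sets, we fill in the undecided pairs at a density $\rho$ slightly larger than $p$. This multiplies the weight of each critical set by $(\rho/p)^D$. On the other hand, each critical set lies almost entirely inside one of $n$ sets of size at most $\sqrt{2N}$. Our main new ingredient, Proposition 5, shows that at density $\rho$ no set this small contains many cliques of the relevant size. The original weight must therefore be tiny.

The proposition uses only the absence of a family of subgraphs with very small expected count. This allows Breaker to replace randomness by an Erdős–Selfridge potential [6].

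Throughout, graphs on $[n]$ are identified with their edge sets. A graph $G$ *avoids* a family $\mathcal F$ if no $F\in\mathcal F$ satisfies $F\subseteq G$.

## 2. Small sets contain few large cliques

Fix $\rho_0\in(0,1)$. In this section $q$ is sufficiently large in terms of $\rho_0$, and
$$0<\rho\le\rho_0,\qquad b=1/\rho,\qquad n\le b^q.$$
All logarithms in this section are to base $b$. All estimates are uniform in $b\ge1/\rho_0$.

**Proposition 5.** There is a family $\mathcal F$ of graphs on $[n]$ with
$$\sum_{F\in\mathcal F}\rho^{|F|}\le b^{-2q^2} \tag{3}$$
such that every graph $G$ on $[n]$ avoiding $\mathcal F$ has the following properties.

- **(P1)** Every set of $c\le q$ vertices has at most $\max\{nb^{-c},1\}\,b^{\sqrt q}$ common neighbours.
- **(P2)** Every $W\subseteq[n]$ with $n|W|\le b^{q-q^{0.9}}$ contains at most $b^{9q^{7/4}}$ cliques of size $q$.

A *clique tuple* is a tuple of distinct, pairwise adjacent vertices of $G$. We first construct $\mathcal F$. The auxiliary property below is in the spirit of the deletion method [10].

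**Lemma 6.** There is a family $\mathcal F$ satisfying (3) such that every $G$ avoiding $\mathcal F$ satisfies (P1) and the following.

- **(P3)** Let $1\le s\le q$, let $W_1,\dots,W_s\subseteq[n]$ be nonempty, and put $z=\max_i|W_i|$. There is a graph $H$ with $|H|\le 2q^4z$ such that every clique tuple in $W_1\times\dots\times W_s$ spans at most $1+\sum_i\log|W_i|$ edges outside $H$.

*Proof.* For each $1\le c\le q$, put in $\mathcal F$ all complete bipartite graphs with parts of sizes $c$ and
$$t=\left\lceil\max\{nb^{-c},1\}\,b^{\sqrt q}\right\rceil .$$
Since $t\ge b^{\sqrt q}\ge4q^2$, their contribution to (3), for a given $c$, is at most
$$n^c\left(\frac{enb^{-c}}{t}\right)^t\le b^{q^2}\left(eb^{-\sqrt q}\right)^t\le b^{q^2-t}\le b^{-3q^2}.$$
Avoiding these graphs gives (P1), the case $c=0$ being trivial.

Next, for each choice of $s,W_1,\dots,W_s$, write $h=\sum_i\log|W_i|$ and $T=4q^2z$. Put in $\mathcal F$ every graph that has at least $T(h+1)$ edges and is a union of $T$ complete graphs, each on the entries of a tuple in $W_1\times\dots\times W_s$. There are at most $b^{hT}$ such graphs, so they contribute at most $b^{-T}$.

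For a given $z$ there are at most $qn^{qz}\le qb^{q^2z}$ choices of $s,W_1,\dots,W_s$. The whole sum in (3) is therefore at most
$$qb^{-3q^2}+q\sum_{z\ge1}b^{-3q^2z}\le b^{-2q^2}.$$

To prove (P3), start with $H=\emptyset$. While some clique tuple in the product spans more than $h+1$ edges outside $H$, add all its edges to $H$. After $T$ steps, $H\subseteq G$ would belong to $\mathcal F$. So the process stops earlier, with $|H|\le T\binom q2\le2q^4z$. ∎

The graph $H$ is useful only between sets with $|W_i||W_j|$ much larger than $z$. The next lemma finds a scale at which there are enough such pairs.

**Lemma 7.** Let $0<\varepsilon\le1$ and $g\ge1$, and suppose that
$$8g/\varepsilon\le h_1\le\dots\le h_r\le r/(2+\varepsilon).$$
Then there is $s\in[r]$ such that at least $\sum_{i\le s}h_i+2gs$ pairs $i<j\le s$ satisfy $h_i+h_j\ge h_s+g$.

*Proof.* Let $s$ be the least index with $(2+\varepsilon)h_s\le s$, and fix $i\le s$. Suppose that $j\le s$ and $h_i+h_j<h_s+g$. Then $j<s$, because $h_i\ge g$. By the minimality of $s$,
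$$j<(2+\varepsilon)h_j<(2+\varepsilon)(h_s+g-h_i)\le s-(2+\varepsilon)(h_i-g).$$
The last expression is positive, since $h_i\le h_s$, so it bounds the number of such $j$. Hence the number of $j\in[s]\setminus\{i\}$ with $h_i+h_j\ge h_s+g$ is at least
$$(2+\varepsilon)(h_i-g)-1\ge 2h_i+8g-3g-1\ge2h_i+4g.$$
Sum over $i\le s$ and divide by two. ∎

*Proof of Proposition 5.* Take $\mathcal F$ from Lemma 6, and let $G$ avoid it. It remains to prove (P2). Set
$$\varepsilon=q^{-0.1},\qquad g=q^{0.65},\qquad a=8g/\varepsilon=8q^{3/4},\qquad\theta=q^{-1/4}.$$
Let $W$ be as in (P2). We may assume that it contains a $q$-clique. Write $L=\log n$ and $m=\log|W|$. Since $m\le L$, we have
$$L+m\le(1-\varepsilon)q,\qquad m\le q/2. \tag{4}$$

A *box* is a product $B=W_1\times\dots\times W_q$ of nonempty subsets of $W$, called its *sides*. Let $\kappa(B)$ be the number of clique tuples in $B$, and define
$$\operatorname{cost}(B)=a\cdot\#\{i:|W_i|>1\}+\theta\log|B|.$$
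Choose a box $B$ maximizing $\kappa(B)\,b^{-\operatorname{cost}(B)}$. (This is analogous to passing to a spread subfamily in sunflower arguments [2].) Then $\kappa(B)>0$, and every box $B'\subseteq B$ satisfies
$$\kappa(B')\le\kappa(B)\left(|B'|/|B|\right)^\theta. \tag{5}$$

If all sides of $B$ are singletons, the maximum equals $1$. Comparing with the box $W^q$ then gives
$$\kappa(W^q)\le b^{aq+\theta q^2}=b^{9q^{7/4}},$$
as required.

Suppose instead that exactly $r\ge1$ sides are not singletons. Reorder the coordinates so that these are $W_1,\dots,W_r$ and the numbers $h_i=\log|W_i|$ satisfy $h_1\le\dots\le h_r$. We derive a contradiction in four steps.

**Step 1: $h_1>a$.** Replace $W_1$ by the single vertex that occurs most often as the first coordinate of a clique tuple in $B$. This divides $\kappa$ by at most $b^{h_1}$ and lowers the cost by $a+\theta h_1$. Maximality gives $h_1\ge a+\theta h_1>a$.

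**Step 2: $(2+\varepsilon)h_r\le r$.** By (5), every vertex of $W_r$ is the $r$th coordinate of some clique tuple in $B$. Thus $W_r$ lies in the common neighbourhood of the $c=q-r$ distinct vertices in the singleton sides. By (P1),
$$h_r\le\max\{L-c,0\}+\sqrt q.$$
Since $h_r>a>\sqrt q$, it follows that $h_r\le L-c+\sqrt q$. Also $h_r\le m\le q/2$. Using (4), we obtain
$$(2+\varepsilon)h_r\le(L-c+\sqrt q)+m+\varepsilon q/2\le r+\sqrt q-\varepsilon q/2\le r.$$

**Step 3: every clique tuple contains a large star of one sparse graph.** By Steps 1 and 2, Lemma 7 applies. Let $s$ be the index it provides. Call a pair of distinct indices $i,j\le s$ *large* if $h_i+h_j\ge h_s+g$. Apply (P3) to $W_1,\dots,W_s$ to obtain a graph $H$ with $|H|\le2q^4b^{h_s}$.

Let $x\in B$ be a clique tuple. There are at least $\sum_{i\le s}h_i+2gs$ large pairs, and at most $1+\sum_{i\le s}h_i$ of them have $x_ix_j\notin H$. So at least $gs$ large pairs have $x_ix_j\in H$. Hence there are $i\le s$ and $J\subseteq[s]\setminus\{i\}$ such that
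$$|J|\ge g,\quad\text{and for all } j\in J,\ \ \{i,j\}\text{ is large and }x_ix_j\in H. \tag{6}$$

**Step 4: covering by small boxes.** For an ordered large pair $(i,j)$, let
$$X_{ij}=\{v\in W_i:\ |N_H(v)\cap W_j|>b^{-g/2}|W_j|\}.$$
Summing degrees in $H$ and using $h_s-h_j\le h_i-g$ gives
$$|X_{ij}|\le2|H|\,b^{g/2-h_j}\le4q^4b^{h_i-g/2}\le b^{-g/3}|W_i|.$$

Consider the following two kinds of sub-boxes of $B$, discarding empty products.

1. For an ordered large pair $(i,j)$, replace $W_i$ by $X_{ij}$. There are at most $q^2$ such boxes, each of size at most $b^{-g/3}|B|$.
2. Take $v\in[n]$ and $J\subseteq[s]$ with $|J|\ge g$ such that $|N_H(v)\cap W_j|\le b^{-g/2}|W_j|$ for all $j\in J$. Replace $W_j$ by $N_H(v)\cap W_j$ for each $j\in J$. There are at most $2^qn\le2^qb^q$ such boxes, each of size at most $b^{-g^2/2}|B|$.

These boxes cover all clique tuples $x\in B$. Indeed, take $i$ and $J$ from (6). If $x_i\in X_{ij}$ for some $j\in J$, then $x$ lies in a box of the first kind. Otherwise it lies in the box of the second kind given by $v=x_i$ and $J$.

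Summing (5) over this cover and dividing by $\kappa(B)$ yields
$$1\le q^2b^{-\theta g/3}+2^qb^{q-\theta g^2/2}=q^2b^{-q^{0.4}/3}+2^qb^{q-q^{1.05}/2}.$$
The right side is less than $1$ for large $q$, a contradiction. ∎

## 3. The weight of the critical sets

Let $k$ be sufficiently large in terms of $p_0$, let $0<p\le p_0$, and let $n,N$ satisfy (2). Set
$$u=\lceil3k^{11/12}\rceil,\qquad D=u^2,\qquad q=k-2u,\qquad\rho=p^{1-u/k},\qquad b=1/\rho.$$
Then $p<\rho\le\sqrt{p_0}$, $D<\binom k2$ and $k\le2q$. Moreover,
$$(1-u/k)(q-q^{0.9})\ge k-3u-k^{0.9}\ge k-10k^{11/12}+\log_{1/p}\sqrt2 .$$
So (2) implies
$$n\sqrt{2N}\le b^{q-q^{0.9}}. \tag{7}$$
In particular $n\le b^q$. Fix the family $\mathcal F$ given by Proposition 5 with $\rho_0=\sqrt{p_0}$.

A *position* is a pair $(E^+,E^-)$ of disjoint graphs on $[n]$. Pairs of vertices in neither graph are *free*. For an edge set $A$ and $x\in(0,1)$, define
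$$w_x(A)=\begin{cases}x^{|A\setminus E^+|}&\text{if }A\cap E^-=\emptyset,\\0&\text{otherwise.}\end{cases}$$
For a vertex set $U$, write $w_x(U)$ for the weight of the complete graph on $U$. Define also
$$\Psi=n^k\sum_{F\in\mathcal F}w_\rho(F).$$
Since $n^k\le b^{2q^2}$, inequality (3) shows that $\Psi\le1$ in the empty position.

Call a $k$-set *critical* if it spans no pair of $E^-$ and exactly $D$ free pairs. Put $\eta=p^{17k^{7/4}}$. By (2) we have $N\le p^{-2k}$, so
$$N\eta\le p^{16k^{7/4}}. \tag{8}$$

**Lemma 8.** In every position with $|E^+|\le N$,
$$\sum_{U\text{ critical}}w_p(U)\le\eta\,(1+\Psi).$$

*Proof.* Order the vertices by nondecreasing degree in $E^+$. Let $W_v$ be the set of $E^+$-neighbours of $v$ that come after $v$. Every vertex of $W_v$ has degree at least $|W_v|$, so $|W_v|\le\sqrt{2N}$.

Let $U$ be critical, and charge each of its free pairs to the earlier endpoint. One of the first $u$ vertices of $U$, say $v$, is charged at most $D/u=u$ times. At least $k-u$ vertices of $U$ come after $v$, and $U$ spans no pair of $E^-$. Hence
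$$|U\cap W_v|\ge k-2u=q.$$

Now let $G$ be any graph avoiding $\mathcal F$. A critical set that is a clique in $G$ can be specified by a vertex $v$, a $q$-clique of $G$ inside $W_v$, and $2u$ common neighbours of that clique. By (7), property (P2) applies to every $W_v$. By (P1), every $q$-set has at most $b^{\sqrt q}$ common neighbours. So the number of critical sets that are cliques in $G$ is at most
$$n\cdot b^{9q^{7/4}}\cdot b^{2u\sqrt q}\le b^{10k^{7/4}}\le p^{-10k^{7/4}}. \tag{9}$$

Keep the position fixed, and form a random graph $G$ by adding each free pair to $E^+$ independently with probability $\rho$. Then $\Pr[A\subseteq G]=w_\rho(A)$ for every edge set $A$.

Let $Z\le n^k$ be the number of critical sets. The expected number of them that are cliques in $G$ is $Z\rho^D$. By (9) and the union bound,
$$Z\rho^D\le p^{-10k^{7/4}}+n^k\Pr[G\text{ does not avoid }\mathcal F]\le p^{-10k^{7/4}}+\Psi.$$
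Multiplying by $(p/\rho)^D=p^{u^3/k}\le p^{27k^{7/4}}$ gives $Zp^D\le\eta(1+\Psi)$. The left side is the sum in the statement. ∎

Lemma 8 makes no assumption about how the position arose, so it applies to both the game and the query problem.

## 4. Breaker's strategy: proof of Theorem 1

Take $p=1/2$ and
$$N=\left\lfloor2^{2k/3-7k^{11/12}}\right\rfloor,\qquad n=4N.$$
Then $n\sqrt N\le2^{k-10.5k^{11/12}+2}$, so (2) holds for large $k$. We use the notation of Section 3.

It suffices to show that Breaker can stop Maker from building $K_k$ within $N$ moves on the board $K_n$. Indeed, the first $N$ rounds touch at most $4N$ vertices. On the infinite board, Breaker can therefore simulate a game on $K_n$, extending a bijection between the touched vertices of the two boards after each move.

On $K_n$, let $E^+$ be Maker's graph and $E^-$ Breaker's graph. Call a $k$-set *active* if Maker owns all but at most $D$ of its pairs. Define the potential
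$$\Phi=\frac{n^k}{8}\sum_{F\in\mathcal F}w_\rho(F)+\sum_{U\text{ active}}w_{1/2}(U).$$
The first part equals $\Psi/8$. The second part acquires new terms during play, as in the dynamic games of [12]. Initially no set is active, so $\Phi\le1/8$.

For a free pair $e$, let $\Phi(e)$ be the sum of the current terms of $\Phi$ whose edge set contains $e$. **Breaker always claims a free pair maximizing $\Phi(e)$.**

The two players' moves have the following effects.

- When Breaker claims $e$, the potential falls by $\Phi(e)$. No set becomes active, and no value $\Phi(e')$ increases.
- When Maker claims $e'$, each existing term containing $e'$ is multiplied by $2$ or by $1/\rho<2$. So the sum of the existing terms rises by at most $\Phi(e')$. Each newly active set is critical or has weight zero.

Let $\Phi_t$ be the potential just after Maker's $t$th move. Let $\Phi'_t$ be the same sum without the sets that became active on that move. The observations above and Breaker's rule give
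$$\Phi'_1\le1/4,\qquad\Phi'_{t+1}\le\Phi_t.$$
Just after Maker's $t$th move we have $\Psi\le8\Phi'_t$. For $t\le N$, Lemma 8 therefore gives
$$\Phi_t\le\Phi'_t+\eta\,(1+8\Phi'_t).$$
By (8), $9N\eta<1/2$. Induction on $t$ now yields
$$\Phi_t\le1/4+9t\eta<1\qquad\text{for all }t\le N.$$

A $K_k$ in Maker's graph would be an active set of weight $1$. Hence Maker has no $K_k$ after $N$ moves, and
$$\tau(k)\ge N+1>2^{2k/3-7k^{11/12}}.$$
The limit follows from Gebauer's bound $\tau(k)\le k^{O(1)}2^{2k/3}$ [9]. ∎

## 5. Adaptive queries

*Proof of Theorem 2.* By conditioning on its internal randomness, we may assume that the algorithm is deterministic. We may also assume that it never repeats a query. Let $E^+$ and $E^-$ be the sets of pairs found to be edges and non-edges, respectively. If the algorithm stops early, keep the position unchanged until time $N$.

Conditional on the history up to time $t$, the free pairs are independently edges with probability $p$. This has two consequences.

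First, the conditional probability that a set $U$ is a clique of $G(n,p)$ equals its current weight $w_p(U)$.

Second, querying a pair of $F$ multiplies $w_\rho(F)$ by $1/\rho$ with probability $p$, and by $0$ otherwise. Other queries leave $w_\rho(F)$ unchanged. Since $p<\rho$, the values $\Psi_t$ of $\Psi$ form a supermartingale, and so $\mathbb E\Psi_t\le1$.

Suppose that the algorithm reveals a clique on a $k$-set $U$. The number of free pairs in $U$ falls from $\binom k2>D$ to $0$, by at most one per query. So $U$ is critical at some time $t\in[N]$. By the union bound, Lemma 8 and (8),
$$
\begin{aligned}
\Pr[\text{a }K_k\text{ is revealed}]
&\le\sum_{t=1}^N\Pr[\text{some set critical at time }t\text{ is a clique}]\\
&\le\sum_{t=1}^N\eta\,(1+\mathbb E\Psi_t)\le2N\eta\le p^{k^{7/4}}.
\end{aligned}
$$
This proves the theorem. ∎

*Proof of Corollary 3.* Fix $\alpha>1+\delta/2$ and let $k=\lceil\alpha\log_2n\rceil$. Modify the algorithm so that, whenever its output has at least $k$ vertices, it queries all pairs among $k$ of them. It now makes at most $N=\lfloor n^\delta\rfloor+\binom k2$ queries, and it reveals a $K_k$ whenever the original algorithm succeeds.

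For large $n$, condition (2) holds with $p=1/2$, so the success probability tends to zero. Thus $\alpha_\star(\delta,\ell)\le1+\delta/2$ for every $\ell\le\infty$. The matching lower bounds are given by (1). ∎

*Proof of Corollary 4.* Let $N=\lfloor p^{-2k/3+7k^{11/12}}\rfloor$. A strategy making $N$ queries touches at most $2N$ vertices. After relabelling them in order of appearance, we may regard it as querying $G(n,p)$ with $n=2N$. Condition (2) holds for large $k$, so Theorem 2 gives $f(K_k,p)\ge N+1$.

For the online Ramsey number, take $p=1/2$ and let Painter colour each edge uniformly at random. Applying Theorem 2 to each colour shows that any fixed Builder strategy wins within $N$ moves with probability at most $2\cdot2^{-k^{7/4}}<1$. So no strategy guarantees a win within $N$ moves, and $\tilde r(k,k)\ge N+1$. ∎

**Remark.** The error term $k^{11/12}$ has not been optimized. Our argument determines the exponential growth rate of $\tau(k)$, but it does not show that Gebauer's bound is tight up to a polynomial factor.
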